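\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VF}{\mathrm{VF}}
\newcommand{\Lie}{\mathrm{Lie}}
\DeclareMathOperator{\dv}{div}
\newcommand{\tips}[2]{\genfrac{}{}{0pt}{}{#1}{#2}}

\title[Affine surfaces with the algebraic density property]{The classification of affine surfaces with the algebraic density property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the normal complex affine surfaces that have the algebraic density property relative to a finite set. They form four families, described by the boundary divisor and the canonical class. A smooth affine surface has the algebraic density property if and only if it belongs to one of these families and its complete algebraic vector fields have no common zero. In particular we obtain a surface with the algebraic density property whose group of algebraic automorphisms is finite.
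\end{abstract}

\maketitle

\section{Introduction}

This article determines which normal complex affine surfaces have the algebraic density property, up to finitely many exceptional points.

\smallskip

A vector field is \emph{complete} if its flow exists for all complex times. For an affine variety $X$ we write $\VF(X)$ for the Lie algebra of algebraic vector fields and $\Lie(X)$ for the subalgebra generated by the complete ones.

\begin{definition}[\cite{Var1}]
A smooth affine variety $X$ has the \emph{algebraic density property} if $\Lie(X)=\VF(X)$.
\end{definition}

\begin{definition}[\cite{KLL}]
Let $X$ be a normal affine variety and $A\subsetneq X$ a closed subvariety that contains the singular locus. Let $I_A$ be its ideal and $\VF(X,A)$ the space of algebraic fields vanishing on $A$. Then $X$ has the \emph{algebraic density property relative to $A$} if, for some $\ell$, the module $I_A^\ell\cdot\VF(X,A)$ lies in the Lie algebra generated by the complete fields in $\VF(X,A)$.
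\end{definition}

These properties imply the corresponding holomorphic density properties, which are the hypotheses of the Anders\'en--Lempert approximation theorem.

In dimension two the algebraic density property is known for $\CC^2$ \cite{AL}, for $\CC\times\CC^*$ \cite{KK1}, for Danielewski surfaces \cite{KK2}, for Danilov--Gizatullin surfaces \cite{Don}, and for smooth Gizatullin surfaces of type $[[0,0,-r_2,-r_3]]$ \cite{AKP}. Relative versions hold for toric surfaces \cite{KLL} and for Gizatullin surfaces with reduced degenerate fibre \cite{A}. The holomorphic density property was also proved for the smooth surfaces of \cite{A} and for the smooth surfaces $x^2y=a(z)+xb(z)$ \cite{Leu}. The torus $(\CC^*)^2$ does not have the algebraic density property \cite{And}.

Kaliman, Kutzschebauch and Leuenberger \cite{KKL} studied the \emph{generalized Gizatullin surfaces}, on which the flows of complete algebraic fields have an orbit with finite complement. Andrist, Kutzschebauch and Poloni \cite{AKP} asked which of them have the density property or its algebraic version. Andrist \cite{A} conjectured the algebraic version for all homogeneous Gizatullin surfaces. We answer the algebraic question and prove this conjecture.

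\smallskip

A \emph{completion} of a normal affine surface $X$ is a normal projective surface $\bar X\supset X$ that is smooth along $D=\bar X\setminus X$ and in which $D$ has simple normal crossings. The \emph{weight} of a component of $D$ is its self-intersection number. A \emph{fork} is a rational component $E$ that meets the rest of $D$ in exactly three points, two of which lie on rational $(-2)$-curves that meet no other component. These two curves are its \emph{tips}.

\begin{definition}\label{deftypes}
The surface $X$ is of \emph{type I, II, III} or \emph{IV} if it has a completion whose boundary is a tree of rational curves of the following shape, where all curves called $T$ have weight $-2$.
\begin{enumerate}
\item[(I)] A chain.
\item[(II)] $\displaystyle\tips{T_1}{T_2}>E-C_1-\dots-C_n$, with $n\geq1$ and $C_n^2=0$.
\item[(III)] $\displaystyle\tips{T_1}{T_2}>E-T_3$.
\item[(IV)] $\displaystyle\tips{T_1}{T_2}>E-C_1-\dots-C_n-E'<\tips{T_1'}{T_2'}$, where either $n\ge1$ and $C_1^2=0$, or $n=0$, $E^2=-1$ and $E'^2\geq-1$.
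\end{enumerate}
A boundary of the shape (IV) with arbitrary weights on $E,C_i,E'$ is a \emph{double fork}.
\end{definition}

Type I consists of $\CC\times\CC^*$ and the Gizatullin surfaces.

\begin{theorem}\label{thmmain}
For a normal affine surface $X$ the following are equivalent.
\begin{enumerate}
\item[(a)] $X$ has the algebraic density property relative to some proper closed subvariety.
\item[(b)] The set $A$ of common zeros of the complete algebraic vector fields is finite, and $X$ has the algebraic density property relative to $A$.
\item[(c)] Either $X$ is of type I or II, or $X$ is of type III or IV and the canonical class $K_X$ has infinite order in the divisor class group.
\end{enumerate}
\end{theorem}

\begin{cor}\label{corsmooth}
A smooth affine surface has the algebraic density property if and only if its complete algebraic vector fields have no common zero and it is
\begin{itemize}
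\item of type I or II, or
\item of type III with $E^2\geq0$, or
\item of type IV with logarithmic Kodaira dimension $-\infty$.
\end{itemize}
In particular, every Gizatullin surface on which the algebraic automorphisms act transitively has the algebraic density property.
\end{cor}

The criteria for the density property in \cite{KK1,AFHKS,ADFHK} are applied with $\CC^+$-actions or overshears, and all previous examples known to us carry a $\CC^+$-action. This turns out not to be necessary.

\begin{theorem}\label{thmexample}
There is a smooth affine surface with the algebraic density property whose group of algebraic automorphisms is finite. There is also a smooth affine surface that satisfies the conditions of Theorem \ref{thmmain} with $A\neq\emptyset$.
\end{theorem}

All surfaces in Theorem \ref{thmmain} have the holomorphic density property relative to $A$ \cite[Prop.~6.2]{KLL}. Our obstructions concern algebraic fields only, so we make no claim about the holomorphic density property of the other surfaces.

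\smallskip

The strategy of finding a submodule inside $\Lie(X)$ is due to Kaliman and Kutzschebauch \cite{KK1}. The use of $\CC^*$-fibrations attached to forks comes from \cite{KKL}. We also rely on the structure theorem for complete fields from that paper, which builds on work of Brunella \cite{Bru} and of Guillot and Rebelo \cite{GR}. We do not use the list of boundary graphs in \cite[Theorem 1.4]{KKL}, and we have not found type III with $E^2\ge0$ in it.

The new ingredient is Lemma \ref{lemformula}. It produces a submodule from two fields that preserve \emph{different} volume forms. Its proof extracts a leading coefficient in a parameter, a device similar to one used by Billig and Futorny \cite{BF} in representation theory.

\smallskip

Section \ref{secboundary} collects facts on boundary divisors, and Section \ref{secfib} constructs fibrations and complete vector fields. The submodule is found in Section \ref{secsubmod}. Theorem \ref{thmmain} and its corollary are proved in Section \ref{secdensity}, and Theorem \ref{thmexample} in Section \ref{secexamples}.

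\section{Boundary divisors}\label{secboundary}

The boundary $D$ of a completion is connected and supports an ample divisor \cite{Goo}. Whenever we use intersection theory or $\PP^1$-fibrations, we tacitly resolve the singular points of $X$. The exceptional curves are disjoint from $D$.

The \emph{valence} of a component $G$ is the number of points in which it meets $D-G$, and $G$ is \emph{branching} if its valence is at least three. The connected components of $D-G$ are the \emph{branches} at $G$. A completion is \emph{minimal} if no $(-1)$-curve in $D$ can be contracted so as to give another completion. We identify a component with its strict transforms, and we use the following standard facts.

\begin{proposition}[{\cite[Section 2]{FKZ}}]\label{propFKZ}
Let $G$ be a branching or non-rational boundary component of a minimal completion. Then $G$ is a boundary component of every completion, with at least the same valence. On all minimal completions it has the same valence, and those branches at $G$ that are rational chains with all weights $\le-2$ are the same.
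\end{proposition}

Blowing up does not affect whether a branch at such a $G$ is negative definite.

\begin{lemma}\label{lemzeros}
Let $D$ be a tree. Consider a chain of non-branching rational components, one of which has weight $\geq0$. By blowing up and down in this chain, either of its ends can be given weight $0$. If an end has weight $0$, then the adjacent component outside the chain can be given any weight.
\end{lemma}

\begin{proof}
Blow up double points until the given curve $C$ has weight $0$. Now blow up a point of $C$, a double point if $C$ has two neighbours, and contract $C$. This replaces $C$ by a new $0$-curve and changes the weight of a chosen neighbour by $1$ or $-1$, as we wish. So we can give a neighbour any weight. We give it weight $0$ and continue along the chain.
\end{proof}

A \emph{volume form} will be a rational section $\Omega$ of the $m$-th power of the canonical bundle that has neither zeros nor poles on the smooth locus of $X$. One exists if and only if $K_X$ is torsion. We call $\Omega$ \emph{logarithmic} if its poles along $D$ have order at most $m$. This does not depend on the completion. For any nonzero rational $m$-canonical form we define the divergence of a field $\xi$ by $\mathcal L_\xi\Omega=m\,(\dv_\Omega\xi)\,\Omega$.

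\begin{lemma}\label{lemlog}
Let $X$ be rational. Suppose that $D$ is a cycle of rational curves, or that $D$ is a double fork and $K_X$ is torsion. Then $X$ has a logarithmic volume form.
\end{lemma}

\begin{proof}
Write $K$ for the canonical class of the resolved completion. If $D$ is a cycle, the residue sequence gives $h^0(K+D)\geq1$. A member of $|K+D|$ has degree zero on all components of $D$, hence on an ample divisor of $\bar X$. So it consists of exceptional curves, and the corresponding form is a logarithmic volume form.

If $D$ is a double fork, put $D^\sharp=D-\frac12(T_1+T_2+T_1'+T_2')$. By adjunction, $K+D^\sharp$ has degree zero on every component of $D$. Let $\Omega$ be a volume form with $m$ even, and let $N$ be the part of $(\Omega)+mD^\sharp$ supported on $D$. Then $N$ is orthogonal to all components of $D$. By the Hodge index theorem it is numerically trivial. Since the surface is rational, $N$ is the divisor of a unit on $X$. We divide $\Omega$ by this unit.
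\end{proof}

\section{Fibrations and complete vector fields}\label{secfib}

A \emph{special fibration} is a regular function $a\colon X\to\CC$ whose general fibre is isomorphic to $\CC$ or $\CC^*$. On a suitable completion it extends to a $\PP^1$-fibration. Let $H$ be the horizontal part of $D$. We call $a$ \emph{twisted} if the general fibre is $\CC^*$ and $H$ is irreducible.

Over a Zariski open subset of the base, the $\PP^1$-fibration is a product with a fibre coordinate $z$, and $H$ is given by $z=\infty$ or by $z^2=r(a)$. Accordingly we put
\[
\theta_a=f(a)\,\partial_z\qquad\text{or}\qquad\theta_a=f(a)\,(z^2-r(a))\,\partial_z .
\]
Here $f\neq0$ is a polynomial that vanishes to high order at the finitely many remaining values. Then $\theta_a$ is regular on $X$ and has no zeros on the general fibre, and its field of constants is $\CC(a)$. All fields in $\CC[a]\,\theta_a$ are complete. If the general fibre is $\CC$, so are those in $\CC[a]\,z\theta_a$. If it is $\CC^*$, we also use the two-valued functions
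\begin{equation}\label{eqtw}
t=\sqrt{r(a)},\qquad w=\frac{z-t}{z+t},
\end{equation}
so that $w$ is a coordinate on the fibre $\CC^*$.

There are two sources of special fibrations. A non-branching $0$-curve in a rational tree $D$ is the fibre over $\infty$ of a special fibration, whose sections are its neighbours. If $E$ is a fork of weight $-1$ in such a tree, then $T_1+2E+T_2$ is the fibre over $\infty$ of a twisted fibration, and $H$ is the third neighbour of $E$. We say that this fibration is \emph{centred at $E$}.

\begin{theorem}[{\cite[Theorem 1.5]{KKL}}]\label{thmKKL}
Let $X$ be a normal affine surface with a nonzero complete algebraic vector field. Either all complete algebraic fields have a common rational first integral, or $X$ is rational and the flow of every complete algebraic field permutes the fibres of some special fibration.
\end{theorem}

\begin{lemma}\label{lemadapted}
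Let $\xi$ be a complete algebraic field, possibly zero, whose flow permutes the fibres of a special fibration $a$. Then $a$ extends to a morphism on a completion with the following properties.
\begin{enumerate}
\item Every fibre contained in $D$ is either a single non-branching component, or is $T_1+2E+T_2$ for a fork $E$ with tips $T_1,T_2$.
\item $\xi$ has no pole along any other component of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any completion on which $a$ is a morphism. Contract each fibre contained in $D$ to a smooth one. Then $H$ meets it with total multiplicity at most two. If $H$ is singular at a point of the fibre, blow up this point and contract the old fibre. After finitely many steps $H$ is smooth there, so it is transversal or simply tangent to the fibre. In the tangent case two blow-ups give $T_1+2E+T_2$.

The flow maps general fibres isomorphically onto each other. So near a general fibre
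\begin{equation}\label{eqnormal}
\xi=\phi(a)\partial_a+(\alpha(a)z+\beta(a))\partial_z
\quad\text{or}\quad
\xi=\phi(a)\partial_a+\alpha(a)\,w\partial_w .
\end{equation}
Hence $\xi$ is regular at the general points of $H$ and tangent to $H$.

In a fibre that meets $X$, the components of $D$ form a negative definite curve, which we contract analytically. By normality $\xi$ is holomorphic at the resulting points, and its local flow preserves $H$. Therefore $\xi$ lifts to the minimal resolution of these points on which the preimage of $H$ has simple normal crossings. This resolution is obtained from the original surface by contracting $(-1)$-curves, and it gives the required completion.
\end{proof}

\begin{lemma}\label{lemrigid}
Suppose that $D$ consists of a fork $E$, its tips, and a rational chain with all weights $\le-2$ as third branch. Then every special fibration is twisted and centred at $E$. Up to an affine change of the base, it is determined by the two $(-2)$-tips in its fibre over $\infty$.
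\end{lemma}

\begin{proof}
On every completion $D-E$ is negative definite and $E$ is branching. So on a completion as in Lemma \ref{lemadapted} the fibre over $\infty$ contains $E$, and it has the form $T+2E+T'$. By Proposition \ref{propFKZ} this completion contracts to the given one, and $T,T'$ are branches at $E$ there. The only points that are blown up on $E$ are $E^2+1$ successive intersection points with the remaining branch. Thus $T$ and $T'$ determine the pencil $|T+2E+T'|$.
\end{proof}

\begin{lemma}\label{lemtwofibres}
Suppose that $D$ is a tree consisting of two full fibres of a $\PP^1$-fibration $a$ and a rational curve $H$ of degree two over the base. Then $K_X$ is torsion.
\end{lemma}

\begin{proof}
Let the two fibres lie over $0$ and $\infty$. Each meets $H$ in a single point, so $a|_H$ is ramified over $0$ and $\infty$ and nowhere else. The rational form $(\frac{da}{a}\wedge\frac{dw}{w})^{2}$ has no zeros or poles on the general fibre in $X$. Let $F$ be a component of a fibre $a=a_0$ of $X$. Its closure meets $H$. At such a point, $a$ and a local equation $y$ of $H$ are coordinates, and $w^{\pm1}$ is the product of $y$, a power of $a-a_0$ and a unit. So the form has no zero or pole along $F$.
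\end{proof}

\begin{lemma}\label{lemfinite}
Let $a,b$ be special fibrations with different general fibres, each with only one horizontal boundary component. Then $(a,b)\colon X\to\CC^2$ is finite, and no curve in $X$ is tangent to both $\theta_a$ and $\theta_b$.
\end{lemma}

\begin{proof}
Take a completion on which both functions extend to morphisms. The function $b$ is unbounded on the general fibre of $a$, so $b=\infty$ on the horizontal component of $a$. The same holds with $a$ and $b$ exchanged. Hence, if $a$ and $b$ are both finite at a point of $D$, they are constant on every component through this point. Since $D$ is connected, they would be finite on all of $D$, which is absurd. So $(a,b)$ is proper, hence finite.

On any curve one of the two functions, say $a$, is nonconstant. Then $\theta_a$ is transversal to the curve at a general point.
\end{proof}

For a subfield $k\subset\CC(X)$ and a boundary component $G$, let $k_G\subset\CC(G)$ be the field of restrictions of those elements of $k$ that have no pole along $G$.

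\begin{lemma}\label{lemfield}
Let $a$ be a special fibration. Let $k\supset\CC(a)$ be a subfield of $\CC(X)$ of finite index $\mathsf n$ that is stable under $\theta_a$.
\begin{enumerate}
\item If the general fibre of $a$ is $\CC$, then $\mathsf n=1$.
\item If $G$ is horizontal for $a$, then $k_G=\CC(G)$.
\item If $a$ is centred at $E$, then $k_E$ defines a map $E\to\PP^1$ of degree $\mathsf n$ that is totally ramified at the point $E\cap H$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subfield $k$ defines a map of degree $\mathsf n$ from the generic fibre $\PP^1$ to a curve over $\CC(a)$, and $\theta_a$ is the pull-back of a rational vector field on that curve. Such a pull-back has a zero or a pole at every ramification point. So the map is ramified only along $H$. This gives (1) by the Riemann--Hurwitz formula.

Statement (2) is trivial for a section, so let $a$ be twisted. Then $k(t)=\CC(a,t,w^{\mathsf n})$, and $k$ is the fixed field of the involution $(t,w)\mapsto(-t,1/w)$ on $k(t)$. The element $t(1-w^{\mathsf n})/(1+w^{\mathsf n})$ of $k$ restricts to $t$ on $H=\{w=0\}$, which proves (2).

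For (3), contract $E$ and then $T_1$. Choose $z$ on the resulting surface, so that $r$ has a simple zero at $a=\infty$. Then $z^2/r$ is a coordinate on $E$, and so is $w+w^{-1}$, with its pole at $E\cap H$. Setting $t=0$ in the description of $k$ gives $k_E=\CC(w^{\mathsf n}+w^{-\mathsf n})$.
\end{proof}

\begin{proposition}\label{proppair}
Let $X\not\cong\CC\times\CC^*$ satisfy condition \textup{(c)} of Theorem \ref{thmmain}.
\begin{enumerate}
\item There are special fibrations $a,b$ as in Lemma \ref{lemfinite}. For types I and II, the general fibre of $b$ is $\CC$.
\item If a subfield $k\subset\CC(X)$ contains $\CC(c)$ and is stable under $\theta_c$ for every special fibration $c$, then $k=\CC(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Once (1) is known, $k$ has finite index $\mathsf n$, and we have to show that $\mathsf n=1$.

\emph{Types I and II.} A surface of type I other than $\CC\times\CC^*$ has two $\CC$-fibrations over $\CC$ with different general fibres \cite{Giz,Dub}. For type II, let $b$ be defined by the $0$-curve $C_n$. By Lemma \ref{lemzeros} we can arrange that $E^2=-1$, and this gives a twisted fibration $a$. In both cases $\mathsf n=1$ by Lemma \ref{lemfield}(1).

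\emph{Type III.} Since $D$ is not negative definite, $E^2\ge-1$. Blow up $E^2+1$ times at the point of $E$ that lies on $T_i$. This gives a twisted fibration $b_i$ centred at $E$. It has poles along the other two tips, but not along $T_i$. As all three $b_i$ have a pole along $E$, none of them is a M\"obius transform of another. By Lemma \ref{lemfield}(3), a map $E\to\PP^1$ of degree $\mathsf n$ is totally ramified at three points. Hence $\mathsf n=1$.

\emph{Type IV.} By Lemma \ref{lemzeros}, or by blowing up at $E\cap E'$, we find twisted fibrations $a$ and $b$ centred at $E$ and $E'$.

If $n=0$, then $E'$ is horizontal for $a$ while $b$ has a pole along it. So the general fibres differ, and Lemma \ref{lemfield}(2) and (3), applied to $E'$, give $\mathsf n=1$.

Let $n\geq1$. Suppose that $a$ and $b$ had the same general fibres. On the completion with $E^2=-1$, the fibre of $a$ containing $E'$ would be the polar set of $b$, and so it would lie in $D$. Then $K_X$ would be torsion by Lemma \ref{lemtwofibres}, contrary to (c). Finally, $E$ is a section of the special fibration defined by $C_1$. So Lemma \ref{lemfield}(2) and (3), applied to $E$, give $\mathsf n=1$.
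\end{proof}

\section{Generating a submodule}\label{secsubmod}

In this section $X$, $a$ and $b$ are as in Proposition \ref{proppair}. We write $L=\Lie(X)$, $\theta=\theta_a$ and $\nu=\theta_b$. Both $\theta(b)$ and $\nu(a)$ are nonzero. After replacing $\nu$ by $b\nu$ if necessary, we may assume that $\theta(\nu(a))\neq0$.

Let $\omega$ be the rational $2$-form with $\iota_\theta\omega=da$, and write $\dv=\dv_\omega$. The fields $f(a)\theta$ have divergence zero. For a rational function $h$, define the field $V_h$ by $\iota_{V_h}\omega=dh$.

\begin{lemma}\label{lemformula}
For $\xi_1,\dots,\xi_m\in L$ with $m\geq1$, put
\[
P=\prod_{j}\xi_j(a),\qquad S=\sum_j\theta(\dv\xi_j)\prod_{i\neq j}\xi_i(a).
\]
Then $V_{\theta(P)}-S\,\theta\in L$.
\end{lemma}

\begin{proof}
Let $s$ be a formal variable. The series $e^{\pm sa}\theta$ have coefficients in $L$. Hence so do
\[
W=[\xi_1,[\xi_2,\dots,[\xi_m,e^{sa}\theta]\dots]]\qquad\text{and}\qquad[e^{-sa}\theta,W].
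\]
Near a general point choose coordinates with $x=a$ and $\theta=\partial_y$. Then $\omega=dy\wedge dx$ and $V_h=h_x\partial_y-h_y\partial_x$. Write $W=e^{sx}(F\partial_x+G\partial_y)$, where $F$ and $G$ are polynomials in $s$.

We use induction on $m$ and the identity $\dv[\xi,W]=\xi(\dv W)-W(\dv\xi)$. They give
\begin{align*}
e^{-sx}\,W&=s^mP\,\partial_y+(\text{terms of degree}<m\text{ in }s),\\
e^{-sx}\dv W&=-s^{m-1}S+(\text{terms of degree}<m-1\text{ in }s).
\end{align*}
On the other hand, $e^{-sx}\dv W=sF+F_x+G_y$. Comparing the coefficients of $s^m$, we see that the coefficient of $s^{m-1}$ in $F$ is $-P_y$. Finally,
\[
[e^{-sx}\partial_y,W]=F_y\,\partial_x+(G_y+sF)\,\partial_y
=F_y\,\partial_x+(e^{-sx}\dv W-F_x)\,\partial_y .
\]
The coefficient of $s^{m-1}$ in this field is $-P_{yy}\partial_x+(P_{xy}-S)\partial_y=V_{\theta(P)}-S\theta$.
\end{proof}

Let $R\subset\CC[X]$ be the linear span of all products $P$ as in the lemma. It is closed under multiplication.

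\begin{lemma}\label{lemideal}
The algebra $R$ contains a nonzero ideal of $\CC[X]$.
\end{lemma}

\begin{proof}
For polynomials $f$ and $g$, the algebra $R$ contains the functions
\begin{equation}\label{eqtwo}
(f(b)\nu)(a)=f(b)\,\nu(a),\qquad[g(a)\theta,\nu](a)=g(a)\,\theta(\nu(a)).
\end{equation}
So $h_0\,\CC[a,b]\subset R$, where $h_0=\nu(a)\,\theta(\nu(a))\neq0$.

Let $k$ be the field of fractions of $R$. It contains $a$ and $b$. It is stable under $\theta$, because $\theta(\xi(a))=[\theta,\xi](a)$. Let $c$ be a special fibration with $\CC(c)\neq\CC(a)$. Then $R$ contains $\theta_c(a)\neq0$ and $c\,\theta_c(a)$, so $c\in k$. The derivation $\theta_c$ maps $a$ and $c$ into $k$, and $k$ is algebraic over $\CC(a,c)$. Hence $k$ is stable under $\theta_c$. Proposition \ref{proppair}(2) now gives $k=\CC(X)$.

Consequently $R$ contains a basis $r_1,\dots,r_N$ of $\CC(X)$ over $\CC(a,b)$. Since $\CC[X]$ is a finite $\CC[a,b]$-module, there is a nonzero $h_1\in\CC[a,b]$ with $h_1\CC[X]\subset\sum_i\CC[a,b]\,r_i$. Then $h_0h_1\CC[X]\subset R$.
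\end{proof}

\begin{proposition}\label{propmodule}
The Lie algebra $L$ contains a nonzero $\CC[X]$-submodule of $\VF(X)$ whose elements are rational multiples of $\theta$.
\end{proposition}

\begin{proof}
Consider the ring of dual numbers $\CC(X)[\varepsilon]$, where $\varepsilon^2=0$. Let $\mathcal R$ be the linear span of all nonempty products of the elements
\[
\xi(a)+\varepsilon\,\theta(\dv\xi),\qquad\xi\in L.
\]
By Lemma \ref{lemformula}, $V_{\theta(P)}-S\theta\in L$ whenever $P+\varepsilon S\in\mathcal R$.

Suppose that $\mathcal R$ contains an element $\varepsilon S_0\neq0$. Then it contains $\varepsilon S_0R$. So $S_0R\,\theta\subset L$, and Lemma \ref{lemideal} finishes the proof.

Otherwise $\mathcal R$ is the graph of a derivation $R\to\CC(X)$. This extends to a derivation $\Delta$ of $\CC(X)$, and
\begin{equation}\label{eqDelta}
\theta(\dv\xi)=\Delta(\xi(a))\qquad\text{for all }\xi\in L.
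\end{equation}
We will derive a contradiction. Put $\delta=\dv\nu$.

First apply \eqref{eqDelta} to $[\theta,\nu]$ and $[a\theta,\nu]$. Their divergences are $\theta(\delta)$ and $a\,\theta(\delta)$, and their values on $a$ are given by \eqref{eqtwo}. We obtain $\Delta(a)\,\theta(\nu(a))=0$. So $\Delta=h\theta$ for a rational function $h$.

Next apply \eqref{eqDelta} to $\nu$ and $b\nu$. We obtain
\[
\theta(\delta)=h\,\theta(\nu(a)),\qquad\delta=h\,\nu(a).
\]
Together these give $\theta(h)=0$, so $h$ is a rational function of $a$.

Define $\omega'$ by $\iota_\nu\omega'=db$, and let $\lambda=\omega/\omega'$. Since $\nu$ preserves $\omega'$, we have $\delta=\nu(\lambda)/\lambda$. Thus $d\lambda/\lambda=h(a)\,da$ on a general fibre of $b$. The function $a$ maps the completion of this fibre onto $\PP^1$. It follows that $h(a)\,da$ has only simple poles on $\PP^1$, with rational residues. So $h=g'/(mg)$ for some $g\in\CC(a)$ and some $m\geq1$.

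Put $\Omega=g(a)^{-1}\omega^{m}$. Then $\dv_\Omega\xi=\dv\xi-h(a)\,\xi(a)$. In particular $\theta$ and $\nu$ preserve $\Omega$. Moreover, \eqref{eqDelta} says that
\begin{equation}\label{eqdivfunction}
\dv_\Omega\xi\in\CC(a)\qquad\text{for all }\xi\in L.
\end{equation}

Every curve of zeros or poles of $\Omega$ in $X$ is tangent to both $\theta$ and $\nu$. By Lemma \ref{lemfinite} there is no such curve, so $K_X$ is torsion. For types III and IV this contradicts condition (c).

For types I and II, let $z$ be the fibre coordinate of $b$. The complete fields $z\nu$ and $bz\nu$ have $\Omega$-divergences $\nu(z)\neq0$ and $b\,\nu(z)$. Then \eqref{eqdivfunction} gives $b\in\CC(a)$, which is false.
\end{proof}

\section{Density property}\label{secdensity}

The implication (b)$\Rightarrow$(a) in Theorem \ref{thmmain} is trivial.

\begin{proof}[Proof of Theorem \ref{thmmain}, \textup{(c)}$\Rightarrow$\textup{(b)}]
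The surface $\CC\times\CC^*$ has the algebraic density property \cite{KK1}, so we may use the notation of Section \ref{secsubmod}. Let $M$ be the sum of all $\CC[X]$-submodules contained in $L$. For $\xi\in L$, $\mu\in M$ and $f\in\CC[X]$ we have
\[
f\,[\xi,\mu]=[\xi,f\mu]-\xi(f)\mu\in L .
\]
Hence $[L,M]\subset M$. By Proposition \ref{propmodule}, $M$ contains a nonzero multiple $\mu$ of $\theta$. It also contains $b[\nu,\mu]-[b\nu,\mu]=\mu(b)\,\nu$. So $M$ has rank two, and the annihilator $J$ of $\VF(X)/M$ is a nonzero ideal.

The identity $\xi(f)\eta=[\xi,f\eta]-f[\xi,\eta]$ shows that $J$ is stable under $L$. By \cite{Sei}, so are the minimal primes over $J$. In view of Lemma \ref{lemfinite}, the zero set of $J$ is therefore finite, and it is contained in $A$.

The set $A$ is finite by the same lemma. It contains the singular points of $X$, since every vector field vanishes there \cite{Sei}. For large $\ell$ we have $I_A^\ell\subset J$, and so $I_A^\ell\cdot\VF(X)\subset L$. As all complete algebraic fields vanish on $A$, this is (b).
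\end{proof}

For the remaining implication we need one more lemma.

\begin{lemma}\label{lemdiv}
Let $\Omega$ be a volume form, and let $\xi$ be a complete algebraic field whose flow permutes the fibres of a special fibration $a$. If $\Omega$ is logarithmic or $a$ is twisted, then $\dv_\Omega\xi$ is constant.
\end{lemma}

\begin{proof}
We may assume that $m$ is even. If the general fibre were $\CC$, then $\Omega/(da\wedge dz)^m$ would be constant on it. So $\Omega$ would have a pole of order $2m$ along $H$, which is excluded.

Hence the general fibre is $\CC^*$, and $\Omega/(da\wedge dw/w)^m$ restricts to a constant multiple of some $w^j$. The pole orders of $\Omega$ at the two ends of the fibre are $m-j$ and $m+j$. Either hypothesis forces $j=0$. Thus $\Omega=g(a)(da\wedge dw/w)^m$ with $g$ rational, and \eqref{eqnormal} gives
\[
\dv_\Omega\xi=\phi'(a)+\frac{\phi(a)\,g'(a)}{m\,g(a)} .
\]
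The field $\phi\,\partial_a$ is complete on $a(X)$. So $\phi$ is a polynomial of degree at most one that vanishes on $\CC\setminus a(X)$. The right-hand side therefore has no pole on $\PP^1\setminus a(X)$. It has none on $a(X)$ either, since the divergence is regular on $X$. Hence it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}, \textup{(a)}$\Rightarrow$\textup{(c)}]
By (a), $\Lie(X)$ contains $I\cdot\VF(X)$ for a nonzero ideal $I$. Each of the following conditions defines a Lie algebra of vector fields that does not contain $I\cdot\VF(X)$. So each of them fails for some complete algebraic field $\xi$.
\begin{enumerate}
\item[(i)] $\xi(f)\in\CC(f)$, for a given nonconstant rational function $f$.
\item[(ii)] $\xi$ has no pole along $G$, for a given boundary component $G$.
\item[(iii)] $\dv_\Omega\xi$ is constant, for a given volume form $\Omega$.
\end{enumerate}
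By (i), the second alternative of Theorem \ref{thmKKL} holds. Then (iii) and Lemma \ref{lemdiv} show that $X$ has no logarithmic volume form.

Fix a minimal completion, and let $G$ be a branching or non-rational component of $D$. By (ii), some complete field has a pole along $G$. Consider the completion that Lemma \ref{lemadapted} provides for this field. By Proposition \ref{propFKZ}, $G$ is a branching or non-rational component there too. So $G$ is the fork $E$ in a fibre $T_1+2E+T_2$. Contracting to a minimal completion and using Proposition \ref{propFKZ} again, we see that $G$ is a fork of $D$.

Thus all components of $D$ are rational, and all branching components are forks. There are four possibilities.

\emph{A chain.} Then $X$ is of type I.

\emph{A cycle.} This is excluded by Lemma \ref{lemlog}.

\emph{One fork.} Its third branch is a chain without $(-1)$-curves. If this chain contains a curve of weight $\geq0$, then $X$ is of type II by Lemma \ref{lemzeros}. Otherwise Lemma \ref{lemrigid} applies. By (i) there are at least two special fibrations with different general fibres. So the third branch is a single $(-2)$-curve, and $X$ is of type III. All special fibrations are twisted, so (iii) and Lemma \ref{lemdiv} show that $K_X$ is not torsion.

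\emph{A double fork.} By Lemma \ref{lemlog}, $K_X$ is not torsion. If some $C_i$ has weight $\geq0$, then $X$ is of type IV by Lemma \ref{lemzeros}. So assume that all $C_i$ have weight $\le-2$.

We have seen that on some completion the branch at $E'$ containing $E$ includes a full fibre. This branch is therefore not negative definite, which forces $E^2\geq-1$. In the same way $E'^2\geq-1$. If $n=0$ and one of these two weights is $-1$, then $X$ is of type IV.

In all other cases we can blow up double points on $E$ and $E'$ until both have weight $-1$ and they are disjoint. Then $T_1+2E+T_2$ and $T_1'+2E'+T_2'$ are disjoint divisors of square zero. So they are full fibres of the same fibration. The third neighbour of $E$ is horizontal, hence it meets $E'$. By Lemma \ref{lemtwofibres}, $K_X$ is torsion, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corsmooth}]
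We have to decide when $K_X$ is torsion for a smooth surface of type III or IV. Such a surface is rational, since it has a special fibration. Let $K$ be the canonical class of the completion.

For type III put $e=E^2\geq-1$ and $D^\sharp=E+\frac12(T_1+T_2+T_3)$. If $K_X$ is torsion, then $K$ is numerically a combination of components of $D$. Both $K$ and $D^\sharp$ are orthogonal to the $T_i$, so they are proportional. From $K\cdot E=-(e+2)$ and $D^\sharp\cdot E=e+\frac32$ we get
\[
K^2=\frac{2(e+2)^2}{2e+3}.
\]
The numerator and denominator are coprime, so $e=-1$. Conversely, let $e=-1$ and contract $E$. Then $T_1+T_2+T_3$ becomes an ample curve of arithmetic genus one with trivial dualizing sheaf. As in Lemma \ref{lemlog} it is anticanonical, so $K_X=0$. These surfaces are the complements of three concurrent lines in smooth cubic surfaces.

For type IV, if $K_X$ is torsion, then Lemma \ref{lemlog} shows that the logarithmic Kodaira dimension is nonnegative. Conversely, let $|m(K+D)|$ be nonempty, with $m$ even. Since $K+D$ has degree $-1$ on each tip, every member contains each tip with multiplicity at least $m/2$. So $m(K+D^\sharp)$ is effective, with $D^\sharp$ as in Lemma \ref{lemlog}. It has degree zero on an ample divisor, hence it is trivial, and $K_X$ is torsion.

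The first statement now follows from Theorem \ref{thmmain}. For the second, note that the finite set $A$ is invariant under all algebraic automorphisms.
\end{proof}

\section{Examples and geometric consequences}\label{secexamples}

Let $\ell_1,\ell_2,\ell_3$ be pairwise independent linear forms on $\CC^2$ with sum zero. Let $c_1,c_2,c_3\in\CC^*$ be not all equal. Blow up $\PP^1_u\times\PP^1$ in the six points
\[
\{u^2=c_i,\ \ell_i=0\},\qquad i=1,2,3 .
\]
Let $X(c_1,c_2,c_3)$ be the complement of $E=\{u=\infty\}$ and of the strict transforms $T_i$ of the lines $\{\ell_i=0\}$.

Every curve disjoint from $E$ lies in a fibre of $u$ and meets some $T_i$. So $3E+T_1+T_2+T_3$ is ample by the Nakai--Moishezon criterion. Thus $X(c_1,c_2,c_3)$ is a smooth affine surface of type III with $E^2=0$, and it satisfies the conditions of Theorem \ref{thmmain}.

Put $z_i=(u^2-c_i)/\ell_i$. The three special fibrations are
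\[
b_1=\ell_1(z_2+z_3),\qquad b_2=\ell_2(z_1+z_3),\qquad b_3=\ell_3(z_1+z_2).
\]
Indeed, take $(\ell_1,\ell_2,\ell_3)=(v,1-v,-1)$. The complement of the two exceptional curves over $\ell_3=0$ is the surface
\[
v(v-1)\,b_3=u^2-c_1+(c_1-c_2)v
\]
in $\CC^3$. It carries the field
\[
\vartheta_3=2u\,\partial_v+\big((2v-1)b_3-(c_1-c_2)\big)\,\partial_u,\qquad\vartheta_3(b_3)=0 .
\]
This field is affine-linear on each fibre of $b_3$, hence complete on that chart. Its zeros are the points of the chart with
\begin{equation}\label{eqcritical}
u=0,\qquad\ell_1^2/c_1=\ell_2^2/c_2 .
\end{equation}
They are the critical points of $b_3$ in the chart. If $c_1\ne c_2$, the corresponding critical values are $(\sqrt{c_1}\pm\sqrt{c_2})^2$.

The function $b_3$ vanishes outside the chart. So for large $N$ the field $b_3^N\vartheta_3$ is regular and complete on the whole surface. We define $\vartheta_1$ and $\vartheta_2$ by symmetry.

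\begin{proof}[Proof of Theorem \ref{thmexample}]
Let $X=X(1,4,16)$, and suppose that the three fields $b_i^N\vartheta_i$ vanish at a point $p$.

First let $u(p)\neq0$. Then $b_1=b_2=b_3=0$ at $p$. If no $\ell_i$ vanishes at $p$, then $z_1=z_2=z_3=0$, which is impossible. If, say, $\ell_3=0$, then $u^2=c_3$, $\ell_1=-\ell_2$ and $z_1=z_2$. This gives $2c_3=c_1+c_2$. But none of the numbers $1,4,16$ is the mean of the other two.

Now let $u(p)=0$, so that $z_i=-c_i/\ell_i\neq0$. For each pair $j\neq k$, either $z_j=-z_k$ or $\ell_j^2/c_j=\ell_k^2/c_k$. The second alternative cannot hold for two pairs, because $1\pm2\pm4\neq0$. So the first holds for two pairs, and then $z_j=z_k$ for the third pair. For this pair the second alternative must hold, and it gives $c_j=c_k$, which is false.

Hence $A=\emptyset$, and $X$ has the algebraic density property.

By Lemma \ref{lemrigid}, an algebraic automorphism permutes $b_1,b_2,b_3$ up to affine maps. Each $b_i$ has finitely many critical values, and at least two. So a subgroup of finite index fixes $b_1$ and $b_2$. This subgroup is finite, since $(b_1,b_2)$ is a finite map.

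For the second statement let $X=X(1,1,2)$. Again each $b_i$ has at least two critical values; those of $b_3$ include $0$ and $4$. By Theorem \ref{thmKKL} and Lemma \ref{lemrigid}, every complete algebraic field is therefore tangent to the fibres of some $b_i$. So it equals $f(b_i)\vartheta_i$ for a rational function $f$. This $f$ is a polynomial, because $\vartheta_i$ has isolated zeros on its chart.

Let $p$ be the point with $u=0$ and $(\ell_1,\ell_2,\ell_3)=(1,1,-2)$. Then $\vartheta_3(p)=0$ by \eqref{eqcritical}, and $b_1(p)=b_2(p)=0$. For general parameters, $\vartheta_3$ restricts to $(c_1-c_2)\partial_u$ on the line $\{\ell_3=0\}$ before blowing up. So it has a pole on the exceptional curves over this line whenever $c_1\neq c_2$. In our example the same observation shows that $\vartheta_1$ and $\vartheta_2$ have poles on curves in $\{b_1=0\}$ and $\{b_2=0\}$. Thus $f(0)=0$ when $i=1$ or $i=2$. Hence $p\in A$.
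\end{proof}

\begin{remark}
Surfaces of type IV with $K_X$ of infinite order exist as well. Blow up $\PP^1_u\times\PP^1_v$ in the points $(j,1)$ for $j=1,2,3,4$, in $(1,0)$ and $(2,0)$, and in $(3,\infty)$ and $(4,\infty)$. Remove the strict transforms of the lines $u=1,2,3,4,\infty$ and $v=0,\infty$. The result is smooth and affine, and its boundary is a double fork with $n=1$ and $C_1^2=0$. The class $K+D^\sharp$ has degree $-\frac12$ on the exceptional curve over $(1,1)$. So $K_X$ is not torsion, by the proof of Lemma \ref{lemlog}.
\end{remark}

The surface $X(1,4,16)$ has the holomorphic density property. By Varolin \cite{Var2}, its holomorphic automorphisms act $m$-transitively for every $m$, and it contains Fatou--Bieberbach domains of both kinds. Nevertheless it has no algebraic action of $\CC^+$ or $\CC^*$. For $\CC^+$-actions the phenomenon persists in higher dimensions.

\begin{cor}
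In every dimension $d\geq2$ there is a smooth affine variety with the algebraic density property that admits no nontrivial algebraic $\CC^+$-action.
\end{cor}

\begin{proof}
Let $X=X(1,4,16)$ and $Y=X\times(\CC^*)^{d-2}$, with torus coordinates $w_j$. A $\CC^+$-action fixes the units $w_j$. So it restricts to each copy of $X$ and is trivial.

Let $f$ be a Laurent polynomial in the $w_j$. The field $f\xi$ is complete whenever $\xi$ is complete on $X$. Hence $\Lie(Y)$ contains $f\xi$ for all $\xi\in\VF(X)$. It also contains the complete fields $g\,w_j\partial_{w_j}$ with $g\in\CC[X]$. Taking brackets, we obtain all fields $f\,\xi(g)\,w_j\partial_{w_j}$. Since $X$ is smooth, the functions $\xi(g)$ span $\CC[X]$. Thus $\Lie(Y)=\VF(Y)$.
\end{proof}

\end{document}
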